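\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}

\title{Hamiltonian transversals in expander families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A \emph{transversal} on a family of graphs with a common vertex set consists of one edge from each graph. We prove that there is a constant $C$ such that any $n$ $C$-expanders on a common set of $n$ vertices have a transversal isomorphic to a Hamiltonian cycle. The graphs may be pairwise edge-disjoint and of bounded degree. This extends the theorem of Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov to transversals, and it gives the transversal form of the Krivelevich--Sudakov conjecture. We deduce it from a theorem for digraphs in which expansion is required only of the family as a whole, so that no individual graph needs to be connected. We also obtain cycles of every length from $2\log_2 n$ to $n$, and, in families of bipartite expanders, cycles of all long even lengths and perfect matching transversals.
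\end{abstract}
\maketitle

\section{Introduction}

Sufficient conditions for a Hamiltonian cycle are mostly of two kinds. Some, like those of Dirac, Ore and Fan, ask for large degrees. Others ask for expansion, and these apply to graphs of bounded degree. In this paper, we show that expansion remains sufficient when each edge of the cycle must be taken from a different graph.

Let $\mathcal G=\{G_1,\dots,G_s\}$ be a family of graphs, not necessarily distinct, on a common vertex set $V$. We call the indices \emph{colors}. A set $E$ of edges is a \emph{partial transversal} on $\mathcal G$ if there is an injection $\phi:E\to[s]$ with $e\in E(G_{\phi(e)})$ for each $e\in E$. It is a \emph{transversal} if $|E|=s$, and a \emph{Hamiltonian transversal} if it also forms a Hamiltonian cycle. The same definitions apply to digraphs, where all paths and cycles are directed. Our digraphs have no loops, and we regard a graph as a digraph by replacing each edge with two opposite arcs.

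Joos and Kim \cite{Joos} proved that $n$ graphs on $n$ vertices, each of minimum degree at least $n/2$, have a Hamiltonian transversal. Bradshaw \cite{Bradshaw} proved bipartite analogues for Hamiltonicity, bipancyclicity and perfect matchings, and asked whether more general conditions for Hamiltonicity also carry over to transversals. Ore's condition has recently been shown to do so \cite{LLWW,ZhangYou}, and a Fan-type condition is treated in \cite{Chen}; see \cite{Survey} for further results on dense families. For sparse families, the results that we know concern random graphs. Ferber, Han and Mao \cite{FHM} proved a Dirac-type theorem for subgraphs of independent copies of $G(n,p)$ with $p=\omega(\log n/n)$. Anastos and Chakraborti \cite{AC} studied random subgraphs of Dirac graphs, and Christoph, Martinsson and Milojevi\'c \cite{CMM} found Hamiltonian cycles with every color pattern in independent copies of $G(n,C\log n/n)$. In a related model, Aigner-Horev, Hefetz and Person \cite{AHP} found rainbow Hamiltonian cycles in a single sparse pseudorandom graph whose color classes are small, so that there are many more than $n$ colors.

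We will consider the following deterministic condition. A graph or digraph on $n\ge3$ vertices is a \emph{$C$-expander} if
\begin{itemize}
\item[(a)] each set $S$ of fewer than $\frac n{2C}$ vertices has at least $C|S|$ out-neighbors and at least $C|S|$ in-neighbors outside $S$;
\item[(b)] there is an arc from $S$ to $T$ whenever $S$ and $T$ are disjoint sets of at least $\frac n{2C}$ vertices.
\end{itemize}
Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov \cite{DMMPS} proved the following theorem.

\begin{theorem}\label{thmDMMPS}
For every sufficiently large $C$, every graph that is a $C$-expander is Hamiltonian.
\end{theorem}

An $(n,d,\lambda)$-graph is a $d$-regular graph on $n$ vertices whose nontrivial eigenvalues have absolute value at most $\lambda$. Such a graph is a $C$-expander once $d/\lambda$ is large in terms of $C$, so Theorem \ref{thmDMMPS} settled the conjecture of Krivelevich and Sudakov \cite{KS} that a large constant ratio $d/\lambda$ forces a Hamiltonian cycle. Our first result is the transversal version.

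\begin{theorem}\label{thmExp}
There is a constant $C$ with the following property. Let $\mathcal G$ be a family of $n$ graphs, or of $n$ digraphs, on a common set of $n$ vertices, each of which is a $C$-expander. Then $\mathcal G$ contains a Hamiltonian transversal. It also contains a partial transversal isomorphic to a cycle of length $\ell$ for each $\ell$ with $2\log_2n\le\ell\le n$.
\end{theorem}

Taking all the graphs equal gives Theorem \ref{thmDMMPS}. Theorem \ref{thmExp} applies whenever each $G_i$ is an $(n,d_i,\lambda_i)$-graph with $d_i/\lambda_i$ at least a large absolute constant. By repeating graphs, it also shows that the union of any number of $C$-expanders has a Hamiltonian cycle that takes a prescribed number of edges from each. The number of graphs clearly cannot be reduced. The lower bound on $\ell$ is best possible up to a constant factor, since there are $C$-expanders of logarithmic girth \cite{LPS}.

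We will deduce Theorem \ref{thmExp} from the following theorem, in which only the family as a whole is required to expand.

\begin{theorem}\label{mainThm}
There is a constant $\mu>0$ with the following property. Let $\mathcal G=\{G_1,\dots,G_n\}$ be a family of digraphs on a common set $V$ of $n$ vertices. Suppose that the following conditions hold.
\begin{itemize}
\item[(L)] For each set $T$ of at least $\mu n$ vertices, all but at most $\mu^2n^2$ pairs $(v,i)\in V\times[n]$ are such that $v$ has both an out-neighbor and an in-neighbor in $T$ in $G_i$.
\item[(S)] For each set $S$ of at most $\mu n$ vertices, there is a partial transversal of $50|S|$ arcs with tails in $S$ and distinct heads, and one of $50|S|$ arcs with heads in $S$ and distinct tails. For each set $K$ of at most $\mu n$ colors, $\bigcup_{i\in K}G_i$ has $50|K|$ vertex-disjoint arcs.
\end{itemize}
Then $\mathcal G$ contains a Hamiltonian transversal, and a partial transversal isomorphic to a cycle of length $\ell$ for each $\ell$ with $2\log_2n\le \ell\le n$.
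\end{theorem}

With $\frac12$ in place of $50$, condition (S) is necessary for a Hamiltonian transversal. Thus, among families satisfying (L), it is the right condition up to a constant factor. At the end of Section \ref{secCor}, we give families that satisfy (L) and (S) although every component of every $G_i$ has bounded size.

Lastly, we obtain sparse counterparts of the three theorems of \cite{Bradshaw}. A bipartite graph with $n\ge3$ vertices in each part is a \emph{bipartite $C$-expander} if each set $S$ of fewer than $\frac n{2C}$ vertices in one part has at least $C|S|$ neighbors, and any two sets of at least $\frac n{2C}$ vertices in opposite parts are joined by an edge.

\begin{theorem}\label{thmBip}
There is a constant $C$ with the following property. Let $\mathcal G$ be a family of bipartite $C$-expanders with a common bipartition into two parts of size $n$.
\begin{itemize}
\item If $\mathcal G$ has $2n$ members, then it contains a Hamiltonian transversal, and a partial transversal isomorphic to a cycle of each even length from $4\log_2n$ to $2n$.
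\item If $\mathcal G$ has $n$ members, then it contains a transversal isomorphic to a perfect matching.
\end{itemize}
\end{theorem}

A partial transversal has too few edges to contain an expander, and our proof does not use Theorem \ref{thmDMMPS}. Instead, we attach colors to vertices, as in the auxiliary digraphs of \cite{Joos} and \cite{FHM}. In the resulting digraph we build a \emph{router}, which closes any system of paths with given first and last vertices into a single cycle. Routers were introduced by Bowtell, Montgomery, M\"uyesser and Pokrovskiy (see \cite[Section 4]{Muyesser}), following the sorting network method of \cite{HMMP} that is also used in \cite{DMMPS}. Those constructions spend at least $\log n$ vertices per path in a graph of logarithmic girth. In Section \ref{secRouter} we spend only a constant number per path, which lets us cover most vertices and colors greedily. In Section \ref{secCover} we set aside a reserve that can cover any small set of exceptional vertices and colors. In Section \ref{secMain} we attach the greedy paths to the router, with the arcs leaving the router colored by their tails and the arcs entering it colored by their heads. The set of colors used on these arcs then does not depend on the paths, and this is how we use every color exactly once.

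\section{Four lemmas on matchings}

The first lemma is a case of the theorem of Aharoni and Haxell \cite{AH}.

\begin{lemma}\label{lemAH}
Let $H_1,\dots,H_a$ be graphs, not necessarily distinct. Suppose that for each $j\ge1$, the union of any $j$ of them has more than $2(j-1)$ pairwise disjoint edges. Then there are pairwise disjoint edges $e_1,\dots,e_a$ with $e_i\in E(H_i)$.
\end{lemma}

\begin{lemma}\label{lemHall}
Let $H$ be a bipartite graph with parts of equal size. Suppose that any two $t$-sets in opposite parts are joined by an edge, and that each set $S$ of fewer than $t$ vertices in one part has at least $|S|$ neighbors. Then $H$ has a perfect matching.
\end{lemma}
\begin{proof}
Otherwise, Hall's theorem gives sets $S,T$ in opposite parts with no edge between them and with $|S|+|T|$ larger than the size of a part. Each of them has fewer neighbors than elements, and one of them has size less than $t$.
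\end{proof}

The next lemma is a form of the standard argument of deleting sets that fail to expand (compare \cite[Section 2]{DMMPS}). A \emph{requirement} on a set $U$ consists of a subset of $U$, called its \emph{domain}, and, for each element of the domain, a family of one- or two-element subsets of $U$, called its \emph{options}. An option of a set is an option of any of its elements.

\begin{lemma}\label{lemClean}
Let $U$ be a finite set, partitioned into blocks of size at most $b$, with $r$ requirements. Let $\kappa,t$ be positive integers, and let $z=2br(2\kappa+1)t$. Suppose that, for each requirement, each $t$-subset of the domain has an option avoiding any given set of at most $z$ elements. Then there is a union of blocks $B$ with $|B|\le z$ such that, for each requirement, each set $S$ of at most $t$ elements of the domain outside $B$ has $\kappa|S|$ pairwise disjoint options avoiding $B$.
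\end{lemma}
\begin{proof}
Begin with $B=\emptyset$. While some set $S$ violates the conclusion for some requirement, \emph{charge} the elements of $S$ to that requirement, and take a maximal family of disjoint options of $S$ avoiding $B$. Add to $B$ every block that meets $S$ or one of these options. This adds at most $b(2\kappa+1)|S|$ elements, and afterwards every option of $S$ meets $B$.

Suppose that at some moment a requirement has been charged at least $t$ elements, and consider the first such moment. Each requirement has been charged fewer than $2t$ elements, so $|B|\le z$. But some $t$-subset of a domain has no option avoiding $B$, a contradiction. Hence the process stops with $|B|\le z$.
\end{proof}

The last lemma allows a matching to be built one edge at a time, with deletions. It goes back to Friedman and Pippenger \cite{FP} and Feldman, Friedman and Pippenger \cite{FFP}; see also \cite{DKN}. We include the short proof.

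\begin{lemma}\label{lemOnline}
Let $H$ be a bipartite graph with parts $\Pi$ and $R$, and write $\Gamma(J)$ for the neighborhood of $J\subseteq \Pi$. Suppose that $|\Gamma(J)|\ge2|J|$ whenever $|J|\le2s$. Then there is a class of matchings, called \emph{extendable}, which contains the empty matching, is closed under deleting edges, and has the following property. If $M$ is extendable, $|M|<s$, and $p\in\Pi$ is unmatched, then $M+pu$ is extendable for some $u\in R$.
\end{lemma}
\begin{proof}
Let $f(J)=|\Gamma(J)\setminus V(M)|-|J\setminus V(M)|$, and call $M$ extendable if $f(J)\ge0$ whenever $|J|\le2s$. The empty matching is extendable, and deleting an edge from $M$ does not decrease $f$.

Now let $M$ and $p$ be as in the statement. Call $J$ \emph{tight} if $|J|\le2s$ and $f(J)=0$. As $f(J)\ge|J|-|M|$, tight sets have size less than $s$. As $f$ is submodular, the union of two tight sets is therefore tight. Hence the union $J_0$ of all tight sets not containing $p$ is tight. Since $f(J_0\cup\{p\})\ge0$, the vertex $p$ has a neighbor $u\notin\Gamma(J_0)\cup V(M)$. Adding $pu$ to $M$ lowers $f(J)$ only if $p\notin J$ and $u\in\Gamma(J)$. In that case $J$ is not tight, and $f(J)$ drops by only one.
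\end{proof}

\section{A router of linear size}\label{secRouter}

There are no colors in this section. A \emph{$(Y,X)$-system} is a family of vertex-disjoint paths, possibly single vertices, whose set of first vertices is $Y$ and whose set of last vertices is $X$. These paths need not lie in any particular digraph. A vertex set $W$ of a digraph $D$, disjoint from $X\cup Y$, is a \emph{router} for $(Y,X)$ if every $(Y,X)$-system avoiding $W$ can be completed, by adding arcs of $D$, to a single cycle whose additional vertices are exactly those of $W$.

\begin{proposition}\label{propRouter}
There is an integer $C_0\ge100$ such that the following holds for all $N\ge C_0$. Let $D$ be a digraph whose vertex set is partitioned into $X,Y,R$, with $|X|=|Y|=N$. Suppose that
\begin{itemize}
\item[(i)] $D$ has an arc from $S$ to $T$ for any two sets $S,T$ of at least $N$ vertices;
\item[(ii)] each vertex set $S$ has at least $\min(100|S|,12C_0N)$ out-neighbors in $R$, and at least this many in-neighbors in $R$.
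\end{itemize}
Then $D$ has a router $W\subseteq R$ for $(Y,X)$ with $|W|\le C_0N$. Furthermore, $D$ has a cycle of each length from $2\lceil\log_2N\rceil+1$ to $2C_0N$.
\end{proposition}

The rest of this section proves Proposition \ref{propRouter}. All implicit constants will be absolute and independent of $C_0$, which we choose last.

Let $s=3C_0N$. Give each vertex of $D$ 25 \emph{out-ports}, adjacent to its out-neighbors in $R$, and 25 \emph{in-ports}, adjacent to its in-neighbors in $R$. Add $s$ \emph{free ports} adjacent to all of $R$, and note that $|R|\ge4s$ by (ii). A set $J$ of ports either contains a free port or contains ports of one direction at $|J|/50$ or more vertices. By (ii), Lemma \ref{lemOnline} therefore applies to the ports and $R$.

We maintain an extendable matching, and we say that its vertices in $R$ are \emph{taken}. As long as fewer than $s$ vertices are taken, we may take a new vertex using a free port. We may also \emph{grow} a new out-neighbor or in-neighbor from any vertex that has an unmatched port of that direction. We may \emph{release} a taken vertex, provided that we also release everything grown from it. No vertex will need more than 22 ports of one direction at a time: at most 20 for the trees in Claim \ref{claimHalf}, and two for the following operation.

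\begin{claim}\label{claimConnect}
Let $S$ and $T$ be sets of $j\ge1$ vertices, each vertex being taken or in $X\cup Y$. Then we can \emph{connect} some vertex of $S$ to some vertex of $T$ through at most $4\sqrt{N/j}$ new vertices. If $j=1$, we can do so through exactly $2\lceil\log_2N\rceil$ new vertices. At most $8N$ vertices are taken during the operation.
\end{claim}
\begin{proof}
If $j\ge N$, use (i). Otherwise let $h=\lceil\log_2(N/j)\rceil$. Grow a complete binary out-tree of depth $h$ from each vertex of $S$, and a complete binary in-tree of depth $h$ from each vertex of $T$. Each of the two forests has at least $N$ leaves and fewer than $4N$ new vertices. By (i), there is an arc from a leaf of the first to a leaf of the second. Keep the $2h\le4\sqrt{N/j}$ new vertices on the resulting path, and release the others.
\end{proof}

Since $\sum_{j\le k}\sqrt{N/j}=O(\sqrt{kN})$, repeated use of Claim \ref{claimConnect} gives two operations, each of which keeps $O(\sqrt{kN})$ new vertices. We can \emph{link} a $k$-set to a disjoint $k$-set by $k$ disjoint paths, with no control over the pairing. We can also \emph{chain} $k$ disjoint paths into one path, with no control over their order: at each step, split the current paths into two nearly equal groups, and connect a last vertex in one group to a first vertex in the other.

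The statement about cycle lengths follows at once. Grow a path with $\ell-2\lceil\log_2N\rceil$ vertices, and connect its last vertex to its first. For $\ell\le2C_0N$, this takes fewer than $s$ vertices. We now start again from the empty matching and build the router.

A \emph{switch} is an arc $e$ of $D$, with tail $e^-$ and head $e^+$, that we may later choose to omit from a path. We use two kinds of complete binary trees whose root is a vertex $v$ and whose other nodes are vertex-disjoint switches. For the root, write $v^-=v^+=v$. In a \emph{forward tree}, $D$ contains the arc $e^-f^+$ whenever $f$ is a child of $e$. In a \emph{backward tree}, $D$ contains the arc $f^-e^+$ whenever $f$ is a child of $e$. We can grow both kinds. In a forward tree we grow $f^+$ from $e^-$ and then $f^-$ from $f^+$. In a backward tree we grow $f^-$ from $e^+$ and then $f^+$ from $f^-$.

The next claim is the main step. It halves the number of paths at a cost that is summable over all scales.

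\begin{claim}\label{claimHalf}
Let $X_1,Y_1$ be $k$-sets of vertices, each vertex being taken or in $X\cup Y$, where $\sqrt N<k\le N$. Then we can construct a set $W_1$ of new vertices, and sets $X_2,Y_2\subseteq W_1\cup Y_1$ with $2\le|X_2|=|Y_2|\le k/2$, such that every $(Y_1,X_1)$-system avoiding $W_1$ extends, by arcs of $D$, to a $(Y_2,X_2)$-system whose additional vertices are exactly those of $W_1$. The construction takes $O(N)$ vertices at any one time and keeps $O(k^{1/5}N^{4/5})$ of them.
\end{claim}
\begin{proof}
Add at most nine new vertices to both $X_1$ and $Y_1$, as one-vertex paths, so that both sets have size $10g$. Partition $Y_1$ into $g$-sets $Y^1,\dots,Y^{10}$. Let $t=\lfloor g/2000\rfloor$ and $h=\lceil\log_2(2N/t)\rceil$. As $N$ is large, $t\ge1$ and $t=\Theta(k)$.

Take a set $I$ of $40g$ new vertices, and sets $O_1,\dots,O_{10}$ of $3g$ new vertices each. For each $j\in[10]$, grow a forward tree of depth $h$ from each vertex of $I$, and a backward tree of depth $h$ from each vertex of $O_j$. Call these the \emph{$j$-trees}. Altogether the trees have $O(g2^h)=O(N)$ vertices.

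We first prune the trees. Fix $j$ and $t$-sets $S\subseteq I$ and $T\subseteq O_j$. The $j$-trees rooted in $S$ have at least $2N$ leaves, as do those rooted in $T$. By repeated use of (i), there are $N$ disjoint arcs $e^-f^+$ with $e$ a leaf of the first kind and $f$ a leaf of the second kind. Retain each leaf of each tree independently with probability $p=\min(1,\sqrt{100g/N})$. The probability that none of these $N$ arcs has both of its leaves retained is at most $(1-p^2)^N\le e^{-100g}$. There are at most $10\cdot2^{43g}$ choices of $j,S,T$, so with probability more than $\frac12$, this happens for none of them. By Markov's inequality, with probability at least $\frac12$ we retain only $O(pN)=O(\sqrt{kN})$ leaves. Fix an outcome with both properties, and release every switch that is neither a retained leaf nor an ancestor of one. At each depth, $O(\sqrt{kN})$ switches remain.

Let $H_j$ be the bipartite graph in which $u\in I$ is adjacent to $v\in O_j$ if $D$ has an arc $e^-f^+$, where $e$ is a retained leaf of the $j$-tree at $u$ and $f$ is a retained leaf of the $j$-tree at $v$. We have arranged that any two $t$-sets in opposite parts of $H_j$ are joined by an edge.

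Choose disjoint $g$-sets $E_1,\dots,E_{10}\subseteq I$. We apply Lemma \ref{lemClean} to $I\cup O_1\cup\dots\cup O_{10}$ with $\kappa=1$. The blocks are the singletons of $I$ and $3g$ sets that each contain one vertex of every $O_j$. For each $j$ there are two requirements. One has domain $I$, with the $H_j$-neighbors of a vertex as its options. The other has domain $O_j$, with the $H_j$-neighbors in $E_j$ as options. Here $z=1200t\le0.6g$, so the hypothesis holds, and we obtain a set $B$. The sets $O_j'=O_j\setminus B$ have a common size $w$, with $2g\le w\le3g$. Choose disjoint subsets $X^*,E_1^*,\dots,E_{10}^*$ of $I\setminus B$ with
\[
|X^*|=10g,\qquad |E_j^*|=w-g,\qquad E_j\setminus B\subseteq E_j^*.
\]
By Lemma \ref{lemHall},
\begin{equation}\label{eqMatch}
\text{for each $g$-set $S\subseteq X^*$, the graph $H_j$ has a perfect matching between $S\cup E_j^*$ and $O_j'$.}
\end{equation}

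For each $j$, we now build a path $P_j$ through all remaining switches of the $j$-trees. It visits first the forward switches in order of increasing depth, and then the backward switches in order of decreasing depth. To build it, chain the switches of each kind and depth into one path, and connect these $2h$ paths in the required order. This keeps $O(hk^{1/4}N^{3/4})=O(k^{1/5}N^{4/5})$ vertices, since $h=O(\log(2N/k))$. Let $a_j$ and $b_j$ be the first and last vertices of $P_j$, and define the $(w+1)$-sets
\[
\mathrm{In}_j=Y^j\cup E_j^*\cup\{a_j\},\qquad \mathrm{Out}_j=O_j'\cup\{b_j\}.
\]
Link $X_1$ to $X^*$, and link $\mathrm{Out}_j$ to $\mathrm{In}_{j+1}$ for each $j\le9$. These links keep $O(\sqrt{kN})$ vertices. Let $Y_2=\mathrm{In}_1$ and $X_2=\mathrm{Out}_{10}$, which have size $w+1\le3g+1\le k/2$. Let $W_1$ consist of all vertices kept in this construction, except for the roots outside $X^*\cup\bigcup_j(E_j^*\cup O_j')$.

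Consider any $(Y_1,X_1)$-system avoiding $W_1$, and extend its paths along the links to $X^*$. Let $S_j\subseteq X^*$ be the set of last vertices of the paths that begin in $Y^j$, and take a matching from \eqref{eqMatch} with $S=S_j$. Each edge $uv$ of this matching gives a sequence of switches $e_1,\dots,e_{2h}$, running from $u$ to a leaf of its $j$-tree and then from a leaf of the $j$-tree at $v$ back to $v$. They appear on $P_j$ in this order, and $D$ contains the arcs
\[
ue_1^+,\quad e_1^-e_2^+,\quad\dots,\quad e_{2h-1}^-e_{2h}^+,\quad e_{2h}^-v.
\]
Delete the arcs $e_1,\dots,e_{2h}$ from $P_j$ and add these arcs instead. Distinct matching edges use distinct trees, so we may do this for all of them at once.

Consider the resulting digraph on the paths beginning in $Y^j$, the set $E_j^*$, the vertices of $P_j$, and the set $O_j'$. It is acyclic, since every arc goes forward when these four parts are listed in this order, with each path in its own order. All in-degrees are $1$, except for in-degree $0$ on $\mathrm{In}_j$. All out-degrees are $1$, except for out-degree $0$ on $\mathrm{Out}_j$. Hence it is an $(\mathrm{In}_j,\mathrm{Out}_j)$-system. The links join these ten systems in series to give the required $(Y_2,X_2)$-system.
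\end{proof}

Starting from $(Y,X)$, we apply Claim \ref{claimHalf} until we reach sets $\{y_1,\dots,y_k\}$ and $\{x_1,\dots,x_k\}$ with $2\le k\le\sqrt N$. The sizes decrease geometrically, so $O(N)$ vertices are kept in total. We finish with comparators like those in \cite{HMMP,Muyesser}.

\begin{claim}\label{claimComp}
Taking $O(N)$ vertices at any one time and keeping $O(\log^2N)$, we can construct disjoint paths $e$ and $P$ of new vertices, where $e$ is a single arc, with the following property. The vertices of $e$ and $P$ can also be partitioned into a path of $D$ from $e^-$ to the last vertex of $P$ and a path of $D$ from the first vertex of $P$ to $e^+$.
\end{claim}
\begin{proof}
Let $h=\lceil\log_2N\rceil$, and take a new arc $e=e_0$. Grow a forward tree of depth $h+1$ from $e^-$ and a backward tree of depth $h$ from $e^+$. By (i), there is an arc from the tail of a forward leaf to the head of a backward leaf. Keep only the two branches that lead to these leaves. They give switches $e_1,\dots,e_{2h+1}$ such that $D$ contains $e_i^-e_{i+1}^+$ for every $i$, with indices modulo $2h+2$. Connect $e_1,\dots,e_{2h+1}$, in this order, into a path $P$.

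Now replace the arcs $e_i$ by the arcs $e_i^-e_{i+1}^+$. One of the resulting paths begins at $e_0^-$, traverses the segments of $P$ from $e_i^+$ to $e_{i+1}^-$ with $i$ odd, and ends at $e_{2h+1}^+$. The other begins at $e_1^-$, traverses the segments with $i$ even, and ends at $e_0^+$.
\end{proof}

Construct such a pair $(e^{(i)},P^{(i)})$ for each $i=2,\dots,k$. By Claim \ref{claimConnect}, we can build a path from $x_1$ to $y_1$ through all the arcs $e^{(i)}$, and, for each $i\ge2$, a path from $x_i$ to $y_i$ through $P^{(i)}$. All of this keeps $O(\sqrt N\log^2N)=O(N)$ vertices. Let $W$ consist of these vertices and the sets $W_1$ from all applications of Claim \ref{claimHalf}.

Any $(Y,X)$-system avoiding $W$ extends to a $(\{y_i\},\{x_i\})$-system, and the last $k$ paths close this into disjoint cycles that cover $W$. Each cycle contains one of those $k$ paths. For $i=2,\dots,k$ in turn, if $e^{(i)}$ and $P^{(i)}$ lie on different cycles, replace them with the other two paths from Claim \ref{claimComp}. This merges the two cycles. In either case, $x_i$ is afterwards on the same cycle as $x_1$, so we end with a single cycle. Thus $W$ is a router.

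Only $O(N)$ vertices were ever taken at one time. For a large enough absolute constant $C_0$, this number is at most $C_0N<s$, so all our operations were permitted. This proves Proposition \ref{propRouter}. \qed

\section{Covering small sets of vertices and colors}\label{secCover}

In this section and the next, $\mathcal G$ satisfies (L) and (S), with $\mu$ sufficiently small. We have $n>1/\mu$, since otherwise (L) fails for a one-element set $T$. Thus we may assume that $n$ is as large as we wish. Condition (L) immediately implies the following.
\begin{itemize}
\item[(H)] If $S,T\subseteq V$ and $K\subseteq[n]$ each have more than $\mu n$ elements, then some $G_i$ with $i\in K$ has an arc from $S$ to $T$.
\end{itemize}

We call vertices and colors \emph{objects}, and we define three requirements on the set of objects. An \emph{out-option} of a vertex $v$ is a pair $\{u,i\}$ with $vu\in E(G_i)$. An \emph{in-option} of $v$ is a pair $\{u,i\}$ with $uv\in E(G_i)$. A \emph{color-option} of a color $i$ is the pair of ends of an arc of $G_i$. In each case an option specifies a colored arc.

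For each of the three requirements, every set $S$ of at most $n/300$ elements of the domain has $50|S|$ disjoint options. For $|S|\le\mu n$, this is (S). For larger $S$, fewer than $50|S|$ options cover at most $n/3$ objects, and (H) supplies another option disjoint from them.

A \emph{rainbow linear forest} is a partial transversal, together with its coloring, whose arcs form vertex-disjoint paths. Let $\delta=10^{-6}$.

\begin{proposition}\label{propCover}
There is a set $Q$ of at most $n/4$ objects with the following property. For each set $B$ of at most $\delta n$ objects, there is a rainbow linear forest $F$ with at most $2|B|$ arcs such that
\begin{itemize}
\item each vertex in $B$ is an interior vertex of a path of $F$, and each color in $B$ is used on $F$;
\item all vertices and colors of $F$ belong to $B\cup Q$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $Q_0$ consist of $\lfloor n/10\rfloor$ vertices and $\lfloor n/10\rfloor$ colors. Apply Lemma \ref{lemClean} to the three requirements, allowing only options inside $Q_0$, with singleton blocks, $\kappa=24$ and $t=\lfloor\delta n\rfloor$. The hypothesis follows from (H), and we obtain a set $B_0$ of at most $294\delta n\le n/300$ objects.

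For each requirement, we can choose 24 options for each element of $B_0$ in its domain, with all these options pairwise disjoint. To see this, apply Lemma \ref{lemAH} to 24 copies of the graph of options of each such element. Any $j$ of these graphs come from at least $j/24$ elements, which have more than $2j$ disjoint options. Let $Q$ consist of $Q_0$ and the objects in all the chosen options. Then $|Q|\le n/5+96|B_0|\le n/4$.

For each requirement, every set $S$ of at most $\delta n$ elements of the domain now has $12|S|$ disjoint options inside $Q$. Indeed, we use the chosen options if at least half of $S$ lies in $B_0$, and otherwise we apply the conclusion of Lemma \ref{lemClean} to $S\setminus B_0$.

Let $B$ be given. We assign two out-options and two in-options to each vertex of $B$, and two color-options to each color of $B$, so that all the assigned options lie in $Q$ and are pairwise disjoint. This is possible by Lemma \ref{lemAH}, since any $j$ of these requests include requests of one kind from at least $j/6$ objects, and these objects have at least $2j$ disjoint options in $Q$.

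Say that an object \emph{owns} the objects in the options assigned to it. Each object has at most one owner, so the cycles of the ownership relation are disjoint. For each object on such a cycle, discard the option that contains its successor on the cycle. The ownership relation is now acyclic. Every vertex of $B$ still has an out-option and an in-option, and every color of $B$ still has a color-option.

Process the objects of $B$ in an order in which owners precede the objects that they own. When we reach a vertex, at most one chosen arc is incident with it, namely an arc chosen by its owner. If the vertex has no outgoing arc, choose the arc of one of its out-options. If it has no incoming arc, choose the arc of one of its in-options. When we reach a color that is not yet used, choose the arc of one of its color-options.

At the moment an option is chosen, neither of its objects has been used, because neither has been processed and neither has another owner. Hence the colors are distinct, no cycle is created, and all in-degrees and out-degrees are at most $1$. The chosen arcs form the required forest.
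\end{proof}

\section{A Hamiltonian transversal: Proof of Theorem \ref{mainThm}}\label{secMain}

Let $C_0$ be as in Proposition \ref{propRouter}, and set
\[
\eta=\frac1{200C_0},\qquad\gamma=10^{-7}\min(\eta,\delta),\qquad m=\lfloor\eta n\rfloor,\qquad t=\lceil\gamma n\rceil .
\]
We take $\mu$ small enough that $\mu<\gamma/2$ and $(2\mu/\eta)^{\gamma/2}<1/8$. Let $Q$ be as in Proposition \ref{propCover}. Choose disjoint vertex sets $X,Y,Z_1,Z_2,R$ outside $Q$ with
\[
|X|=|Y|=m,\qquad|Z_1|=|Z_2|=\lfloor m/4\rfloor,\qquad|R|=\lfloor n/8\rfloor,
\]
and write $\Omega=X\cup Y\cup R$. Fix two disjoint sets of colors outside $Q$, of sizes $|\Omega|$ and $m$. Let $c$ be a bijection from $\Omega$ to the first, and let $c'$ be a bijection from $X$ to the second. We define two auxiliary digraphs on $V$:
\[
E(D)=\{uv: u\in\Omega,\ uv\in E(G_{c(u)})\},\qquad E(D')=\{uv: v\in X,\ uv\in E(G_{c'(v)})\}.
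\]
Thus an arc of $D$ receives its color from its tail, and an arc of $D'$ receives its color from its head.

\begin{claim}\label{claimJoined}
We may choose $c$ and $c'$ so that $D$ has an arc from every $t$-subset of $\Omega$ to every $t$-subset of $V$, and $D'$ has an arc from every $t$-subset of $V$ to every $t$-subset of $X$.
\end{claim}
\begin{proof}
Choose the bijections uniformly at random. Fix a $t$-set $T\subseteq V$, and call $v$ \emph{bad for $i$} if $v$ lacks an out-neighbor or an in-neighbor in $T$ in $G_i$. By (L), all but at most $\mu n\le t/2$ colors have at most $\mu n$ bad vertices. Suppose that $t$ vertices $u\in\Omega$ are bad for $c(u)$. Then there are $\lceil t/2\rceil$ colors $i$, each with at most $\mu n$ bad vertices, such that $c^{-1}(i)$ is bad for $i$. For a given set of such colors, this has probability at most
\[
\left(\frac{\mu n}{m-t}\right)^{t/2}\le\left(\frac{2\mu}{\eta}\right)^{\gamma n/2}<8^{-n}.
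\]
The same bound holds for $c'$. There are at most $4^n$ choices for $T$ and the set of colors, so the claim follows from a union bound.
\end{proof}

Next, we apply Lemma \ref{lemClean} to the set of objects, with $\kappa=100$ and the following seven requirements.
\begin{center}
\begin{tabular}{cll}
& Domain & Options of an element\\ \hline
(1) & $V$ & its out-neighbors in $X$, in $D'$\\
(2) & $X$ & its in-neighbors in $Z_1$, in $D'$\\
(3) & $V$ & its in-neighbors in $Y$, in $D$\\
(4) & $Y$ & its out-neighbors in $Z_1$, in $D$\\
(5) & $\Omega$ & its out-neighbors in $R$, in $D$\\
(6) & $\Omega$ & its in-neighbors in $R$, in $D$\\
(7) & $[n]$ & its color-options inside $Z_2$
\end{tabular}
\end{center}
To define the blocks, pair the vertices of $X$ with those of $Y$. Each pair $x,y$ gives a block $\{x,y,c(x),c(y),c'(x)\}$. Each $u\in R$ gives a block $\{u,c(u)\}$, and all other blocks are singletons. Here
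\[
z=14070t\le\min(\delta n,\ m/100).
\]
Each of $X,Y,Z_1,Z_2,R$ has at least $z+t$ vertices, so the hypothesis of the lemma follows from Claim \ref{claimJoined} and (H). Let $B$ be the resulting set of objects, and write $X',Y',Z_1',Z_2',R'$ for the five sets with $B$ removed. By the choice of blocks, $X'$ and $Y'$ have a common size $N$, with $0.99m\le N\le m$.

\begin{claim}\label{claimApply}
Proposition \ref{propRouter} applies to the subdigraph of $D$ induced by $X'\cup Y'\cup R'$.
\end{claim}
\begin{proof}
Condition (i) follows from Claim \ref{claimJoined}, as $N\ge t$. For sets of size at most $t$, condition (ii) follows from (5) and (6). By Claim \ref{claimJoined}, a larger set has at least $|R'|-t$ out-neighbors and at least $|R'|-t$ in-neighbors in $R'$, and $|R'|-t\ge0.06n\ge12C_0N$.
\end{proof}

Every cycle in $D$ is a partial transversal, since its arcs have distinct tails. As $N\le n/4$, Claim \ref{claimApply} gives the required cycle whenever $2\log_2n\le\ell\le2C_0N$. We now fix $\ell$ with $2C_0N\le\ell\le n$; this range includes $\ell=n$. Let $W\subseteq R'$ be a router for $(Y',X')$ with $|W|\le C_0N$. Call the $3N+|W|$ colors in
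\[
c(X'\cup Y'\cup W)\cup c'(X')
\]
\emph{reserved}. Since $B$ is a union of blocks, no reserved color lies in $B$, and by construction none lies in $Q$.

Let $F$ be the rainbow linear forest that Proposition \ref{propCover} gives for $B$. It has at most $4z$ vertices. It avoids $X',Y',W,Z_1',Z_2'$ and all reserved colors. Since $\ell-3N-|W|\ge N\ge m/2+4z$, we can choose
\begin{itemize}
\item a set $V_1$ of $\ell-2N-|W|$ vertices outside $X'\cup Y'\cup W$ that contains $V(F)\cup Z_1'\cup Z_2'$;
\item a set $K_1$ of $\ell-3N-|W|$ unreserved colors that contains all colors of $F$.
\end{itemize}
Note that $|V_1|-|K_1|=N$.

\begin{claim}\label{claimPaths}
There is a rainbow linear forest that partitions $V_1$ into $N$ paths and uses exactly the colors of $K_1$, such that each vertex of $Z_1'$ is a one-vertex path and no path begins or ends in $B$.
\end{claim}
\begin{proof}
Extend $F$ to a maximal rainbow linear forest on $V_1\setminus(Z_1'\cup Z_2')$ with colors in $K_1$. Counting one-vertex paths, it has at least $|V_1|-m/2-|K_1|\ge0.49m$ paths. Split them into two groups of more than $\mu n$ paths each. By maximality, no arc of an unused color of $K_1$ goes from a last vertex in the first group to a first vertex in the second. By (H), at most $\mu n\le t$ colors of $K_1$ are unused.

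None of these colors lies in $B$, since $F$ uses every color of $B$. By (7) and Lemma \ref{lemAH}, we can therefore use each of them on one arc inside $Z_2'$, with these arcs disjoint. Add these arcs and all the remaining vertices of $Z_1'\cup Z_2'$. The resulting forest has $|V_1|-|K_1|=N$ paths, and each vertex of $B$ is already interior in $F$.
\end{proof}

Let $A^{\mathrm{first}}$ and $A^{\mathrm{last}}$ be the sets of first and last vertices of these paths. Both have size $N$, contain $Z_1'$, and avoid $B$. By (3), (4), Claim \ref{claimJoined} and Lemma \ref{lemHall}, the digraph $D$ has a perfect matching from $Y'$ to $A^{\mathrm{first}}$. Likewise, by (1) and (2), the digraph $D'$ has a perfect matching from $A^{\mathrm{last}}$ to $X'$. These matchings extend our paths to a $(Y',X')$-system on $V_1\cup X'\cup Y'$, and the router completes this system to a cycle of length $|V_1|+2N+|W|=\ell$.

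The forest uses the colors of $K_1$, the first matching uses $c(Y')$, and the second uses $c'(X')$. The arcs added by the router belong to $D$ and have distinct tails in $X'\cup W$, so they use $c(X'\cup W)$. These four sets of colors are disjoint, and no color is repeated. This completes the proof. \qed

\section{Expanders, bipancyclicity and perfect matchings: Proofs of Theorems \ref{thmExp} and \ref{thmBip}}\label{secCor}

Let $\mu\le10^{-3}$ be as in Theorem \ref{mainThm}, and let $C=3/\mu^2$.

\begin{proof}[Proof of Theorem \ref{thmExp}]
A directed cycle of length at least three in a symmetric digraph gives a cycle in the corresponding graph, so it suffices to consider digraphs. If $n\le2C$, then every $G_i$ is complete by (b), and the theorem is trivial. Otherwise let $a=\lceil\frac n{2C}\rceil\le n/C$.

Given a set $T$ of at least $\mu n$ vertices, choose an $a$-set $T_0\subseteq T$. By (b), in each $G_i$ fewer than $a$ vertices outside $T_0$ lack an out-neighbor in $T_0$, and fewer than $a$ lack an in-neighbor there. Hence at most $3an\le\mu^2n^2$ pairs are exceptional, which proves (L).

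Let $S$ be a set of at most $\mu n$ vertices. In each $G_i$, it has at least $50|S|$ out-neighbors. This follows from (a) if $|S|<a$; otherwise (b) gives at least $n-|S|-a\ge50|S|$ out-neighbors. We can therefore choose greedily one arc with tail in $S$ from each of $50|S|$ graphs, with distinct heads. The same holds with arcs reversed. Finally, by (b), a maximal set of disjoint arcs in any one $G_i$ misses fewer than $2a$ vertices, so it has at least $50\mu n$ arcs. Thus (S) holds, and Theorem \ref{mainThm} applies.
\end{proof}

This proof used (a) only with $50|S|$ in place of $C|S|$.

\begin{proof}[Proof of Theorem \ref{thmBip}]
Label the two parts $\{p_1,\dots,p_n\}$ and $\{q_1,\dots,q_n\}$. For each $G\in\mathcal G$, let $\vec G$ be the digraph on $[n]$ that has an arc $jk$ whenever $j\ne k$ and $q_jp_k\in E(G)$. For any labeling, $\vec G$ satisfies (b), and it satisfies (a) with $(C-1)|S|\ge50|S|$ in place of $C|S|$. Hence the conclusion of Theorem \ref{thmExp} holds for any $n$ of these digraphs.

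If $\mathcal G$ has $n$ members, then a Hamiltonian transversal on the digraphs $\vec G$ corresponds to a perfect matching transversal on $\mathcal G$.

Suppose that $\mathcal G$ has $2n$ members. By Lemma \ref{lemHall}, each has a perfect matching. Drisko's theorem \cite{Drisko}, in the form given by Aharoni and Berger \cite{AB}, states that any $2n-1$ matchings of size $n$ in a bipartite graph have a partial transversal that is a matching of size $n$. We may therefore choose the labeling so that $p_1q_1,\dots,p_nq_n$ is a partial transversal on $\mathcal G$. Apply the conclusion of Theorem \ref{thmExp} to the digraphs of the $n$ unused graphs. A cycle $(j_1,\dots,j_\ell)$ that is a partial transversal on these digraphs gives the cycle $(p_{j_1},q_{j_1},\dots,p_{j_\ell},q_{j_\ell})$ of length $2\ell$, which is a partial transversal on $\mathcal G$.
\end{proof}

We end this section with the example promised in the introduction. Let $\Lambda$ be any group of order $n$, and let $L_1,\dots,L_n$ be lists of $d$ independent uniformly random elements, where $d$ is a large absolute constant. Let $G_i$ have the arcs from $v$ to $vg$ for $v\in\Lambda$ and $g\in L_i\setminus\{1\}$. When $\Lambda=\mathbb Z_2^k$, each component of each $G_i$ has at most $2^d$ vertices. Nevertheless, (L) and (S) hold with probability tending to $1$ as $n\to\infty$, so this family has a Hamiltonian transversal.

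To check (L), fix $T$, and let $\xi_i$ be the proportion of vertices that lack an out-neighbor or an in-neighbor in $T$ in $G_i$. The $\xi_i$ are independent and have mean at most $p=2(1-\mu/2)^d$. By Chernoff's bound, $\sum_i\xi_i>\mu^2n$ with probability at most $(ep/\mu^2)^{\mu^2n}\le4^{-n}$, and we take a union bound over $T$. For (S), with high probability every list contains an element other than $1$, so every $G_i$ has at least $n/3$ disjoint arcs. Also with high probability, the first entries of the lists take at least $n/2$ distinct values other than $1$, so each single vertex has at least $n/2$ disjoint out-options and at least $n/2$ disjoint in-options.

\section{Conclusion}

Theorem \ref{thmExp} shows that constant expansion, like the conditions of Dirac and Ore, forces a Hamiltonian transversal with no spare graphs. Theorem \ref{mainThm} shows that it is enough for the family to expand collectively. We have not tried to optimize the constants, and the value of $C$ that our proof gives is very large.

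Two questions remain. First, our method gives no control over the order of the colors along the cycle. Do any $n$ $C$-expanders have a Hamiltonian cycle whose $i$th edge lies in $G_i$ for every $i$? The corresponding statement is known for minimum degree $(\frac12+o(1))n$ \cite{BMPS} and for random graphs of logarithmic degree \cite{CMM}. Second, can (L) be replaced in Theorem \ref{mainThm} by its consequence (H)? Condition (H) allows each $G_i$ to have maximum out-degree $1$, as in a Latin square, and in that case the auxiliary digraphs $D$ and $D'$ do not expand.

\end{document}
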